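\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\stufe}{\mathcal N}
\newcommand{\h}{\mathcal H}
\newcommand{\Cusp}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\B}{\mathcal B}
\newcommand{\Orb}{\mathcal O}
\newcommand{\Sn}{\mathfrak S_n}

\begin{document}

\title[Siegel newforms of square-free level]{Newforms and Hecke relations for Siegel cusp forms of arbitrary degree and square-free level}
\author{Claude}
\date{Autonomous unpublished manuscript}

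\begin{abstract}
We develop an Atkin--Lehner theory for Siegel cusp forms on $\Gamma_0(\stufe)$, for every degree and weight, square-free $\stufe$, and arbitrary character. Each irreducible Hecke module of such forms contains a newform, unique up to a scalar, and the classical Hecke operators at the primes dividing $\stufe$ generate the module from this form. We also construct commuting self-adjoint Hecke operators at these primes whose common eigenspaces in each irreducible module have dimension 1. No genericity or temperedness is assumed for these results.
\end{abstract}

\maketitle

\section{Introduction}

Much of the arithmetic of elliptic modular forms rests on the theory of newforms \cite{AL}, \cite{Li}. It singles out one cusp form for each system of Hecke eigenvalues, and it says how to produce all the others from that one. For Siegel modular forms of degree $n>1$ on $\Gamma_0(\stufe)$ much less is known, even when $\stufe$ is square-free.

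For Siegel Eisenstein series of square-free level, Walling diagonalised the Hecke operators at all primes, in degree 2 \cite{W1} and then in any degree \cite{W2}. She also showed in \cite{W1} that, for trivial character, the operators at the primes dividing $\stufe$ generate all the Eisenstein series from a single one. Dickson \cite{Di} studied these operators on Klingen Eisenstein series. For cusp forms of degree 2, Schmidt \cite{Sch} defined oldforms and newforms of square-free level using the list of Iwahori-spherical representations of $GSp(4)$. With that definition one automorphic representation can contain several independent newforms (see \cite[\S3.2]{DPSS}). Roberts and Schmidt \cite{RS} obtained uniqueness in degree 2 by working with paramodular groups instead. In higher degree, definitions of old or new subspaces have been proposed in \cite{Ra} and, for principal congruence subgroups, in \cite{KWY}. We know of no earlier uniqueness or generation theorem for cusp forms on $\Gamma_0(\stufe)$ in arbitrary degree.

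Here we prove both, for every degree $n$, weight $k$, square-free level $\stufe$ and character $\chi$. We first refine the notion of level. If $q\mid\stufe$ is prime and $\chi_q^2=1$, the cusp forms split into $n+1$ \emph{types} $0,1,\ldots,n$ according to the representation of $Sp_n(\Z/q\Z)$ that they generate. When $\chi_q=1$, type 0 means level $\stufe/q$. We call a form of a given type \emph{new} if it is orthogonal to everything obtained from forms of lower type by the classical Hecke operators.

Our main result (Theorem 3.10) is that every cuspidal automorphic representation that meets the space of cusp forms contains exactly one newform up to a scalar, and that the classical operators at the primes dividing $\stufe$ generate from it all forms of level $\stufe$ in that representation. This applies to lifts and to small weights as well as to forms of general type. For $n=1$ and $\chi=1$ it is the decomposition of Atkin and Lehner.

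We then construct an orthogonal basis of simultaneous eigenforms at all primes, in which forms from the same representation have different eigenvalues (Theorem 3.11). Together with Arthur's classification, this gives multiplicity one (Corollary 3.12). Finally, for $\chi=1$ we show that the standard $L$-function of a newform of type $(r_q)$ has conductor dividing $\prod q^{2r_q}$, with equality at each prime where the representation is generic (Theorem 3.13).

Theorems 3.10 and 3.11 use no classification of representations. They follow from a few relations in the non-commutative Hecke algebra at $q$ (Proposition 3.5). These relations are modelled on those of the $q$-Onsager current algebra of Baseilhac, Koizumi and Shigechi \cite{BK}, \cite{BS}. Algebras of that kind are known to be Schur dual to affine Hecke algebras of type $C$ \cite{Fan}. The uniqueness of the newform was suggested by the theorem of Nomura and Terwilliger \cite{NT} that the extreme eigenspaces of a tridiagonal pair over $\C$ have dimension 1. We do not use these results, and we prove the relations directly. In degree 1, Baruch and Purkait \cite{BP} characterised newforms using Hecke operators supported on the maximal compact subgroup, as is the operator that defines our types.

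\section{Preliminaries}

We fix $n,k\in\Z_+$, a square-free $\stufe\in\Z_+$, and a character $\chi=\prod_{q\mid\stufe}\chi_q$ modulo $\stufe$. We write $\stufe_*$ for the product of the primes $q\mid\stufe$ with $\chi_q^2=1$. The group $Sp_n$ consists of $2n\times2n$ matrices, and $(C_\gamma\ D_\gamma)$ denotes the lower half of $\gamma\in Sp_n$. Let $\Cusp$ be the space of cusp forms $F$ of degree $n$ and weight $k$ with $F|\gamma=\chi(\det D_\gamma)F$ for all $\gamma$ in
$$\Gamma_0(\stufe)=\{\gamma\in Sp_n(\Z):\ C_\gamma\equiv0\ (\stufe)\}.$$
We equip $\Cusp$ with the Petersson product, and we write Hecke operators on the left. The classical operators $T(p)$ and $T_j(p^2)$, $1\le j\le n$, are attached to $\diag(I_n,pI_n)$ and $\diag(p^{-1}I_j,I_{n-j},pI_j,I_{n-j})$; see \cite{HW}. Let $\T$ be the algebra generated by the $T_j(q^2)$ with $q\mid\stufe$, and let $\widetilde\T$ be generated by $\T$ and the $T(q)$ with $q\mid\stufe$.

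Let $J_p$ be the closure of $\Gamma_0(\stufe)$ in $Sp_n(\Z_p)$. For $\gamma\in J_p$ set $\psi_p(\gamma)=\chi_p(\det D_\gamma)$, where $\chi_p=1$ if $p\nmid\stufe$. Let $\h_p$ be the convolution algebra of compactly supported functions on $Sp_n(\Q_p)$ that transform by $\psi_p$ under $J_p$ on both sides. By strong approximation, $\h=\bigotimes_p\h_p$ acts on $\Cusp$, and the adjoint of $f$ is $f^\dagger(\gamma)=\overline{f(\gamma^{-1})}$. Hence $\Cusp$ is an orthogonal sum of irreducible $\h$-modules.

We call an irreducible $\h$-submodule of $\Cusp$ a \emph{constituent}. The constituents are the non-zero intersections of $\Cusp$ with irreducible cuspidal automorphic representations of $Sp_n(\A)$, and each is a tensor product of irreducible $\h_p$-modules. When $\chi=1$, the same construction for $PGSp_n$ gives the algebra $\widetilde\h=\bigotimes_p\widetilde\h_p$ generated by $\h$ and the $T(p)$.

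Now take a prime $q\mid\stufe_*$. Set $a=\sqrt q$ if $\chi_q=1$ and $a=1$ otherwise, and set
$$\alpha=a-a^{-1},\quad\kappa=q-q^{-1},\quad\lambda=1-q^{-1},\quad[m]=\frac{q^m-1}{q-1}.$$
Let $H$ be the Hecke algebra of the standard Iwahori subgroup of $J_q$ with character $\psi_q$. On diagonal matrices $\psi_q$ is invariant under the Weyl group, and $H$ is an affine Hecke algebra of type $C_n$ \cite{IM}, \cite{Ro}. It has self-adjoint generators $K,t_1,\ldots,t_{n-1},K'$, listed in their order along the affine Dynkin diagram. They satisfy the braid relations and
$$(t_i-q)(t_i+1)=0,\qquad K-K^{-1}=K'-K'^{-1}=\alpha.$$
Here the $t_i$ are supported in $J_q$ and $K$ is supported in $Sp_n(\Z_q)$. We have divided the two end generators by a fixed square root of $\chi_q(-1)q$. We have
$$\h_q=eHe,\qquad e=\frac1{[1][2]\cdots[n]}\sum_{u\in\Sn}t_u,$$
where $t_u$ is the product of the $t_i$ along a reduced word for $u$. Note that $t_ie=et_i=qe$.

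We use Bernstein's presentation of $H$ \cite[\S3]{Lu}. Put
$$L=t_1^{-1}\cdots t_{n-1}^{-1}K't_{n-1}\cdots t_1,\qquad X=X_1=LK,\qquad X_{i+1}=q^{-1}t_iX_it_i.$$
Let $R=\C[X_1^{\pm1},\ldots,X_n^{\pm1}]$, a Laurent polynomial ring, and let $H_0$ be generated by $K$ and the $t_i$. Let $s_i$ interchange $X_i$ and $X_{i+1}$, and let $s_0$ invert $X_1$. Then $H=R\otimes H_0$, with multiplication determined by
\begin{equation}\label{cross}
t_if-(s_if)t_i=(q-1)\frac{f-s_if}{1-X_i/X_{i+1}},\qquad
Kf-(s_0f)K=\alpha\frac{f-s_0f}{1-X^{-1}}
\end{equation}
for $f\in R$. Let $\Lambda=R^{\Sn}$, and let $Z$ consist of the elements of $\Lambda$ fixed by $s_0$; then $Z$ is the centre of $H$. Since $\Lambda$ commutes with $e$, we regard $Z$ and $\Lambda$ as subalgebras of $\h_q$.

The presentation shows that $H$ has an anti-automorphism $\sigma$ fixing $K$, the $t_i$ and the $X_j$. The element $L=X(K-\alpha)$ satisfies the second relation in \eqref{cross} in place of $K$. Also, conjugation by $t_u$, with $u$ the longest element of $\Sn$, takes $L,t_i$ to $K',t_{n-i}$. So there is an endomorphism $\tau$ of $H$ fixing the $t_i$ and the $X_j$ with $\tau(K)=L$. It is an automorphism, with inverse $\sigma\tau\sigma$. The anti-automorphism $\tau\sigma$ interchanges $K$ and $L$, since $\tau(K^{-1}X)=L^{-1}X=K$.

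The Jucys--Murphy elements $M_i=q^{1-i}t_{i-1}\cdots t_1Kt_1\cdots t_{i-1}$ commute, and symmetric polynomials in them are central in $H_0$ \cite{AK}. Put $\Omega=M_1\cdots M_n$. We have $X_n=K'M_n$, and $X_n$ commutes with $M_1,\ldots,M_{n-1}$, so $X_n^\dagger=M_nK'=\Omega X_n\Omega^{-1}$. Hence
\begin{equation}\label{adj}
h^\dagger=\Omega\,\sigma(h)\,\Omega^{-1}
\end{equation}
whenever $h$ is a real polynomial in $K$, the $t_i$ and the $X_j^{\pm1}$.

Finally, $X_{n-j+1}\cdots X_n$ is supported on a single Iwahori double coset. Up to $\Sn$, this is the coset of the matrix defining $T_j(q^2)$ or of its inverse, the same alternative holding for all $j$. Also $eX_{n-j+1}\cdots X_ne$ is a positive multiple of the $j$th elementary symmetric polynomial in the $X_i$. On a finite-dimensional module the inverse of $X_1\cdots X_n$ is a polynomial in $X_1\cdots X_n$. So on such a module
\begin{equation}\label{classical}
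\text{the $T_j(q^2)$ generate the image of $\Lambda$ or of $\Lambda^\dagger=\Omega\Lambda\Omega^{-1}$.}
\end{equation}
Our results will hold for both algebras.

\section{Action of Hecke operators on cusp forms of square-free level}

We first dispose of the primes not dividing $\stufe_*$.

\begin{lem}
If $p\nmid\stufe_*$, then $\h_p$ is commutative.
\end{lem}

\begin{proof}
For $p\nmid\stufe$ this is classical, so say $\chi_p^2\ne1$. Each double coset of $J_p$ is represented by a diagonal matrix times an element $u$ of the Weyl group. If the coset supports a non-zero element of $\h_p$, then $u$ fixes the restriction of $\psi_p$ to the diagonal matrices in $J_p$. As $\chi_p^2\ne1$, this forces $u\in\Sn$, so the coset has a diagonal representative. With $\delta=\diag(I_n,pI_n)$, the anti-automorphism $\gamma\mapsto\delta\,{}^t\gamma\,\delta^{-1}$ preserves $J_p$ and $\psi_p$ and fixes diagonal matrices. Thus it induces the identity on $\h_p$, and $\h_p$ is commutative.
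\end{proof}

Through Proposition 3.9 we fix a prime $q\mid\stufe_*$, and all modules are finite-dimensional. For $h\in H$ and $m\in\Z$, set
$$P(h)=[n]ehe,\qquad A=P(K)+\frac{\alpha}{q-1},\qquad\theta_m=\frac{aq^{n-m}-a^{-1}q^m}{q-1}.$$
The $\theta_m$ decrease strictly with $m$, and
\begin{equation}\label{theta}
\theta_{m+1}-q^{-1}\theta_m=-\frac{\kappa a^{-1}q^m}{q-1},\qquad
\theta_m-q^{-1}\theta_{m+1}=\frac{\kappa aq^{n-m-1}}{q-1}.
\end{equation}
When $\chi=1$ we have $\sqrt q\,P(K)F=\sum F|\gamma$, summed over those $\gamma\in\Gamma_0(\stufe)\backslash\Gamma_0(\stufe/q)$ for which $C_\gamma$ has rank 1 modulo $q$.

\begin{lem}
We have $eH_0e=\C[A]$ and $A=\sum_{m=0}^n\theta_mE_m$, where the $E_m$ are orthogonal idempotents with sum $e$. For every $j$, we have $E_lX_j^{\pm1}E_m=0$ when $|l-m|>1$.
\end{lem}

\begin{proof}
We use the following facts from \cite{AK}. The algebra $H_0$ is semisimple, its irreducible modules are indexed by pairs of partitions of total size $n$, and restriction from rank $n$ to rank $n-1$ is given by removing a box. The eigenvalues of the $M_i$ are $aq^c$ for the boxes of the first partition and $-a^{-1}q^c$ for those of the second, where $c$ is the content of the box.

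As for the Weyl group, $e$ has rank 1 on the modules $\rho_m=((n-m),(m))$ and is 0 on the other irreducible modules. The central element $\sum M_i$ acts on $\rho_m$ by $a[n-m]-a^{-1}[m]=\theta_m-\alpha/(q-1)$, and $e(\sum M_i)e=P(K)$. This gives the first statement.

For the second we can assume $n\ge2$. In the algebra generated by $K,t_1,\ldots,t_{n-2}$, let $z_m$ be the central idempotent for $((n-1-m),(m))$, with $z_{-1}=z_n=0$. By the restriction rule, multiplying by $z_{m-1}+z_m$ on either side fixes $E_m$. Since $X_n$ commutes with the $z_m$, the claim holds for $j=n$. Finally, $eX_j^{\pm1}e=q^{\pm(j-n)}eX_n^{\pm1}e$.
\end{proof}

We set $E_m=0$ unless $0\le m\le n$. For an $\h_q$-module $V$, the vectors in $E_mV$ have \emph{type} $m$, and the least $m$ with $E_mV\ne0$ is the \emph{lowest type} of $V$. We call $h\in\h_q$ \emph{tridiagonal} if $E_lhE_m=0$ for $|l-m|>1$.

Put $y_j=X_j+qX_j^{-1}$ and $y=y_1$. Let $H_1$ be the algebra generated by $K$ and $X^{\pm1}$. It commutes with $t_i$ and $X_i$ for $i\ge2$. It is a free left $\C[y]$-module with basis $1,X,K,L$, and we let $B$ denote the $\C$-span of this basis. By \eqref{cross} and its analogue for $L$,
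\begin{equation}\label{Ky}
\begin{split}
Ky&=q^{-1}yK+\kappa L+\lambda\alpha X-(q-1)\alpha,\\
Ly&=qyL+(1-q^2)K-(q-1)\alpha(X-q).
\end{split}
\end{equation}
For a variable $w$ and $h\in H_1$, set
$$g(w)=\prod_{j=2}^n(w-y_j),\qquad Q_h(w)=P\big(hg(w)\big).$$
We will work with the coefficients of
\begin{align*}
G(w)&=(w-y)g(w)=\sum_{j=0}^n(-1)^jG_jw^{n-j},\\
W(w)&=Q_K(w)=\sum_{j=0}^{n-1}(-1)^jW_jw^{n-1-j}.
\end{align*}
So $G_j\in\Lambda$ and $W_0=P(K)$. A star denotes the image under $\tau$; for instance $W^*(w)=Q_L(w)$.

\begin{lem}
The coefficients of $Q_1(w)$ and of $G(w)-(q-1)Q_X(w)$ lie in $Z$.
\end{lem}

\begin{proof}
Set $h_i=\prod_{j\ne i}(X_i-qX_j)/(X_i-X_j)$. For $f\in\C[X^{\pm1}]$, the formula for the Hecke symmetriser \cite[\S5.5]{Mac} gives
$$Q_f(w)=\sum_ih_if(X_i)\prod_{j\ne i}(w-y_j).$$
Write $w=u+q/u$, so that $w-y_j=(u-X_j)(1-q/(uX_j))$. Multiplying the partial fraction expansion
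$$\prod_j\frac{u-qX_j}{u-X_j}=1-(q-1)\sum_i\frac{h_iX_i}{u-X_i}$$
by $G(w)$, we get
$$\prod_j\Big(u+\frac{q^2}u-qX_j-qX_j^{-1}\Big)=G(w)-(q-1)Q_X(w)+(q-1)\frac quQ_1(w).$$
The left side has coefficients in $Z$. Replacing $u$ by $q/u$ leaves $w$ unchanged, and the two resulting identities give the lemma.
\end{proof}

\begin{lem}
The algebra $\h_q$ is generated by $\Lambda$ and $P(H_1)$.
\end{lem}

\begin{proof}
Let $\h'$ be the subalgebra they generate. Let $H^{(m)}$ be spanned by products of elements of $R$, the $t_i$, and at most $m$ factors $K$. Put $k_0=1$ and $k_m=Kt_1\cdots t_{m-1}k_{m-1}$ for $1\le m\le n$. The $k_m$ are the basis elements of $H_0$ given by the shortest representatives of the double cosets of $\Sn$ in the Weyl group. They satisfy $t_ik_m=k_mt_{m-i}$ for $i<m$. By \eqref{cross}, $H=H^{(n)}$ and
$$eH^{(m)}e=eRk_me+eH^{(m-1)}e.$$
As $eH^{(0)}e=\Lambda$, we may assume that $m\ge1$ and $eH^{(m-1)}e\subset\h'$. We must show that $eRk_me\subset\h'$.

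Let $e'$ be the analogue of $e$ for $t_2,\ldots,t_{n-1}$. It commutes with $H_1$, and
\begin{equation}\label{cosets}
[n]e=e'\sum_{j=0}^{n-1}t_1\cdots t_j=e'(1+[n-1]t_1)e'.
\end{equation}
Take Laurent polynomials $f=f(X_1)$ and $b=b(X_1,\ldots,X_{m-1})$. Then $\h'$ contains
$$P(fK)\,ebk_{m-1}e=\sum_{j=0}^{n-1}efKt_1\cdots t_j\,b\,k_{m-1}e.$$
For $j\ge m-1$, the $j$th term is $q^{j-m+1}$ times the term with $j=m-1$.

For $j\le m-1$, we move $b$ to the left by \eqref{cross}. Modulo $eH^{(m-1)}e$, this gives terms in $eRKtk_{m-1}e$ with $t$ a subword of $t_1\cdots t_{m-1}$. Suppose $t$ is a proper subword, so that $m\ge2$, and let $t_i$ be the first letter omitted. Then $t=t't_1\cdots t_{i-1}$ with $t'$ commuting with $K$, and $t_1\cdots t_{i-1}k_{m-1}e$ is a multiple of $k_{m-1}e$. Also $Kk_{m-1}\in H^{(m-1)}$, because $K^2=\alpha K+1$. So these terms lie in $eH^{(m-1)}e$. The full word contributes
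$$[n-m+1]\,ef(X_1)b(X_2,\ldots,X_m)k_me.$$
Hence $efk_me\in\h'$ for every Laurent polynomial $f$ in $X_1,\ldots,X_m$.

Now let $f'$ be a Laurent polynomial in $X_{m+1},\ldots,X_n$. The $t_i$ with $i>m$ commute with $f$ and $k_m$, so in $eff'k_me$ we can replace $f'$ by a symmetric Laurent polynomial in $X_{m+1},\ldots,X_n$. Writing this in terms of power sums, we see that it lies in $\Lambda[X_1^{\pm1},\ldots,X_m^{\pm1}]$. So $eff'k_me\in\h'$.
\end{proof}

We now prove the Hecke relations from which our results follow.

\begin{prop}
{\rm(a)} The $W_j$ are self-adjoint and commute with each other. The $W_j^*$ commute with each other.

{\rm(b)} We have $[W(z),G(w)]=[W(w),G(z)]$, and
$$G(w)AG(z)-G(z)AG(w)=(w-z)[W(z),G(w)].$$

{\rm(c)} The $G_j$ are tridiagonal.

{\rm(d)} There is $c(w)\in Z[w]$ so that
\begin{align}
\kappa W^*(w)&=\lambda wW(w)-AG(w)+q^{-1}G(w)A+c(w),\label{R1}\\
\kappa W(w)&=\lambda wW^*(w)-G(w)A^*+q^{-1}A^*G(w)+c(w).\label{R2}
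\end{align}
\end{prop}

\begin{proof}
(a) This is clear for $n=1$. For $n\ge2$, put $t=t_1$, $e_2=(1+t)/[2]$, and $g_3(w)=\prod_{j\ge3}(w-y_j)$. Since $y+y_2$ commutes with $t$, \eqref{cosets} gives
$$[W(w),W(z)]=[n][n-1](w-z)\,e\,g_3(w)g_3(z)\,e_2K(ty-yt)Ke_2\,e.$$
So it suffices to show that $e_2KtyKe_2$ is fixed by $\sigma$. With $y'=qX+X^{-1}$, we have
$$yK=Ky'-(q-1)\alpha(1+X),\qquad tXe_2=X_2e_2,\qquad e_2y'e_2=\frac q{[2]}\zeta e_2,$$
where $\zeta=X_1+X_2+X_1^{-1}+X_2^{-1}$. The last formula follows from $e_2X_2^{\pm1}e_2=q^{\pm1}e_2X_1^{\pm1}e_2$. By the braid relation, $KtK$ commutes with $e_2$. Therefore
$$e_2KtyKe_2=\frac q{[2]}\,e_2KtK\zeta e_2-(q-1)\alpha\,e_2K(q+X_2)e_2.$$
Both terms are fixed by $\sigma$, as $\zeta$ commutes with $K$ and $t$, and $X_2$ commutes with $K$. So the $W_j$ commute, and by applying $\tau$, so do the $W_j^*$.

In particular $W_j$ commutes with $\Omega e\in\C[A]$. Since $\sigma(W_j)=W_j$, \eqref{adj} shows that $W_j^\dagger=W_j$.

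(b) As $G(w)$ commutes with $e$, and $g(w)$ with $K$, we have
$$[W(z),G(w)]=P\big(g(w)g(z)(yK-Ky)\big),$$
which is symmetric in $w$ and $z$. The second identity follows in the same way from
$$(w-y)K(z-y)-(z-y)K(w-y)=(w-z)(yK-Ky).$$

(c) The coefficient of $w^{n-1}$ in the first identity of (b) gives $[A,G(z)]=-[W(z),G_1]$. The right side is tridiagonal, by (a) and Lemma 3.2. The $\theta_m$ are distinct, so $G(z)$ is tridiagonal.

(d) By \eqref{Ky},
$$K(w-y)=q^{-1}(w-y)K+\lambda wK-\kappa L-\lambda\alpha X+(q-1)\alpha.$$
Multiplying by $g(w)$ and applying $P$, we get \eqref{R1} with
$$c(w)=\lambda\alpha\Big(\frac{G(w)}{q-1}-Q_X(w)\Big)+(q-1)\alpha Q_1(w).$$
By Lemma 3.3, $c(w)\in Z[w]$. Applying $\tau\sigma$ to \eqref{R1} gives \eqref{R2}.
\end{proof}

In the next two propositions, $V$ is a non-zero $\h_q$-module on which $Z$ acts by scalars, and $r$ is its lowest type. We write
$$D(w)=E_rG(w)E_r,\qquad\theta=\theta_r,\qquad\theta'=\theta_{r+1}.$$

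\begin{prop}
On $E_rV$, the coefficients of $W(w)$ and $D(w)$ all commute with each other.
\end{prop}

\begin{proof}
On $E_rV$, set $\Delta=[D(w),D(z)]$ and $\Xi=[W(z),D(w)]=[W(w),D(z)]$. Since $E_{r-1}V=0$ and $G(w)$ is tridiagonal, the identity $[G(w),G(z)]=0$ gives
\begin{equation}\label{through}
E_r\big(G(w)E_{r+1}G(z)-G(z)E_{r+1}G(w)\big)E_r=-\Delta.
\end{equation}
So Proposition 3.5(b) gives
\begin{equation}\label{Xi}
(w-z)\Xi=(\theta-\theta')\Delta.
\end{equation}

Put $Y(w)=AG(w)-q^{-1}G(w)A-\lambda wW(w)$. By \eqref{R1} and Proposition 3.5(a), $[Y(w),Y(z)]=0$. We have
\begin{align*}
E_rY(w)E_r&=\lambda\big(\theta D(w)-wW(w)\big)E_r,\\
E_{r+1}Y(w)E_r&=(\theta'-q^{-1}\theta)E_{r+1}G(w)E_r,\\
E_rY(w)E_{r+1}&=(\theta-q^{-1}\theta')E_rG(w)E_{r+1}.
\end{align*}
Expanding $E_r[Y(w),Y(z)]E_r$ and using \eqref{through} and then \eqref{Xi}, we find
\begin{align*}
0&=\lambda^2\big(\theta^2\Delta-\theta(w-z)\Xi\big)-(\theta'-q^{-1}\theta)(\theta-q^{-1}\theta')\Delta\\
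&=\big(\lambda^2\theta\theta'-(\theta'-q^{-1}\theta)(\theta-q^{-1}\theta')\big)\Delta
=q^{-1}(\theta-\theta')^2\Delta.
\end{align*}
Hence $\Delta=0$, and then $\Xi=0$ by \eqref{Xi}.
\end{proof}

\begin{prop}
Let $v\in E_rV$ be a common eigenvector for the coefficients of $W(w)$ and $D(w)$. Then $U=\Lambda v$ is an $\h_q$-submodule of $V$, $E_rU=\C v$, and
\begin{equation}\label{raise}
E_{m+1}U=\sum_jE_{m+1}G_jE_mU\qquad(m\ge r).
\end{equation}
\end{prop}

\begin{proof}
Write $D(w)v=d(w)v$. Since $G(w)v$ has components only of types $r$ and $r+1$,
\begin{equation}\label{AGv}
AG(w)v=\theta'G(w)v+(\theta-\theta')d(w)v.
\end{equation}
Define a linear form $\mu$ on $B$ by
$$\mu(1)=\mu(K)=0,\qquad\mu(X)=\frac1{q-1},\qquad\mu(L)=\frac{a^{-1}q^r}{q-1}.$$
Then for $h\in B$ and $w\in\C$,
\begin{equation}\label{top}
Q_h(w)v\equiv\mu(h)G(w)v\pmod{\C v}.
\end{equation}
For $h=1$ or $X$ this follows from Lemma 3.3, and for $h=K$ it holds by hypothesis. For $h=L$ it follows from \eqref{R1}, \eqref{AGv} and \eqref{theta}.

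{\bf Step I:} We show that $U$ is a submodule. The coefficients of $g(w)=G(w)/(w-y)$ are monic polynomials in $y$ over $\Lambda$, of degrees $0,\ldots,n-1$. Since $G(y)=0$, they span $\Lambda[y]$ over $\Lambda$. As $H_1=\C[y]B$, \eqref{top} gives $P(H_1)v\subset U$.

Take $f\in\Lambda$ and $h\in H_1$. Write $f=\sum_iX^if_i$ with each $f_i$ a symmetric Laurent polynomial in $X_2,\ldots,X_n$. Then $hf=\sum_if_ihX^i$ and $f_i\in\Lambda[X^{\pm1}]$. So $P(h)f=P(hf)$ lies in the span of $\Lambda P(H_1)$. Thus $U$ is stable under $P(H_1)$, and by Lemma 3.4 it is a submodule.

{\bf Step II:} We compute the action of $A$ on $U$. Let $U_i$ be spanned by the products of at most $i$ of the $G_j$, applied to $v$. Equivalently, $U_i$ is spanned by the vectors $G(w_1)\cdots G(w_i)v$ with distinct $w_1,\ldots,w_i\in\C$.

Put $p_m=\sum_jX_j^m$. For $m\ge1$ we have $p_m+p_{-m}\in Z$, while $\sum_jy_j^m$ is $p_m+q^mp_{-m}$ plus a combination of the $p_l$ with $|l|<m$. So $Z$ and the $G_j$ generate $\Lambda$, and $U=\bigcup_iU_i$.

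For $i\ge1$, set $c_i=(q^i-q^{-i})L+(1-q^{-i})\alpha X$. Induction using \eqref{Ky} gives
$$Ky^i-q^{-i}y^iK-y^{i-1}c_i\in y^{i-1}(\C+\C K)+\sum_{0\le j<i-1}y^jB.$$
Set $\Phi=\prod_{b=1}^i(w_b-y)$ and $\Phi_b=\Phi/(w_b-y)$. The $\Phi_b$ form a basis for the polynomials in $y$ of degree less than $i$. Hence
$$K\Phi=q^{-i}\Phi K+\sum_b\Phi_bh_b$$
with $h_b\in B$. Comparing coefficients of $y^{i-1}$ shows that $\sum_bh_b\equiv-c_i$ modulo $\C+\C K$. Multiplying by $\prod_bg(w_b)$ and applying $P$, we get
$$W_0\prod_bG(w_b)=q^{-i}\Big(\prod_bG(w_b)\Big)W_0+\sum_b\Big(\prod_{l\ne b}G(w_l)\Big)Q_{h_b}(w_b).$$
We apply this to $v$ and use \eqref{top}. We find that $W_0$ preserves $U_i$, and that it acts on $U_i/U_{i-1}$ by the scalar
$$q^{-i}\Big(\theta_r-\frac\alpha{q-1}\Big)-\mu(c_i)=\theta_{r+i}-\frac\alpha{q-1}.$$
So $A$ acts on $U_i/U_{i-1}$ by $\theta_{r+i}$. These scalars are distinct, so $U_i=\bigoplus_{m=r}^{r+i}E_mU$. Taking $i=0$ gives $E_rU=\C v$. Since $U_{i+1}=\sum_jG_jU_i$ and the $G_j$ are tridiagonal, we also get \eqref{raise}.
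\end{proof}

Let $\B$ be the algebra generated by the $W_j$. For an $\h_q$-module $V$, let $V^\tau$ be the same space with $h$ acting as $\tau(h)$.

\begin{prop}
Let $V$ be an irreducible $\h_q$-module of lowest type $r$.

{\rm(a)} The space $E_rV$ is a line $\C v$, and $V=\Lambda v=\Lambda^\dagger v$.

{\rm(b)} The eigenvalues of $Z$, $W(w)$ and $D(w)$ on $v$ determine $V$ up to isomorphism.

{\rm(c)} If $v^*$ spans the space of lowest type in $V^\tau$, then $V=\B^*v=\B v^*$.
\end{prop}

\begin{proof}
(a) By Schur's lemma, $Z$ acts by scalars. Proposition 3.6 provides a vector $v$ to which Proposition 3.7 applies, and $U=V$ by irreducibility. As $\Omega e\in\C[A]$, the vector $v$ is an eigenvector for $\Omega e$. So $\Lambda^\dagger v=\Omega\Lambda v=V$.

(b) Suppose $(V',v')$ has the same eigenvalues. The eigenvalue of $W_0$ determines $r$, so Proposition 3.7 applies to $(v,v')\in V\oplus V'$. This vector generates a submodule whose part of type $r$ is a line. So the submodule is proper, and it maps onto both $V$ and $V'$. Hence $V\simeq V'$.

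(c) By \eqref{R1}, $W^*(w)$ is tridiagonal and
$$\kappa E_{m+1}W^*(w)E_m=-(\theta_{m+1}-q^{-1}\theta_m)E_{m+1}G(w)E_m.$$
The scalar is non-zero by \eqref{theta}. So \eqref{raise} and induction on $m$ show that $E_mV\subset\B^*v$ for all $m$. In the same way, \eqref{R2} shows that $W(w)$ is tridiagonal relative to the $E_m^*$, with
$$\kappa E_{m+1}^*W(w)E_m^*=-(\theta_m-q^{-1}\theta_{m+1})E_{m+1}^*G(w)E_m^*.$$
Now \eqref{raise} for $V^\tau$ gives $V=\B v^*$.
\end{proof}

Next we bring in $T(q)$.

\begin{prop}
Suppose $\chi=1$, and let $\widetilde V$ be an irreducible $\widetilde\h_q$-module. Then the vectors of lowest type in $\widetilde V$ form a line, and this line generates $\widetilde V$ under $T(q)$ and the $T_j(q^2)$.
\end{prop}

\begin{proof}
The Iwahori--Hecke algebra of $PGSp_n$ is obtained by adjoining $\xi=(X_1\cdots X_n)^{1/2}$ to $R$, with \eqref{cross} still valid \cite[\S3]{Lu}. Taking $f=\xi^{-1}$ gives $K\xi^{-1}=\xi^{-1}L$, so conjugation by $\xi$ is $\tau$. We have $\widetilde\h_q=\h_q\oplus\h_q\xi$, and $T(q)$ is a non-zero multiple of $\xi$ or $\xi^\dagger$. So $T(q)$ is an invertible element of $\h_q\xi$.

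Let $V$ be an irreducible $\h_q$-submodule of $\widetilde V$. If $V=\widetilde V$, we are done by Proposition 3.8(a) and \eqref{classical}. Otherwise $\widetilde V=V\oplus\xi^{-1}V$ is induced from $V$, the operator $T(q)$ interchanges the two summands, and $\xi^{-1}V\simeq V^\tau$. In this case $V\not\simeq V^\tau$. Indeed, a suitably scaled isomorphism would extend $V$ to an $\widetilde\h_q$-module, which would be a proper quotient of $\widetilde V$. By Proposition 3.8(a) and \eqref{classical}, it suffices to show that $V$ and $V^\tau$ have different lowest types.

Suppose both have lowest type $r$, and again write $\theta=\theta_r$, $\theta'=\theta_{r+1}$. Let $\omega,d$ be the eigenvalues of $W(w),D(w)$ on $v$, and let $\omega^*,d^*$ be the corresponding eigenvalues for $v^*\in V^\tau$. Define linear forms on $V$ by $E_rx=\ell(x)v$ and $E_r^*x=\ell^*(x)v^*$. Then $\ell W(w)=\omega\ell$, and besides \eqref{AGv} we have
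$$\ell G(w)A=\theta'\ell G(w)+(\theta-\theta')d\,\ell.$$
The same formulas hold with stars. By Proposition 3.8(c), $\ell(v^*)$ and $\ell^*(v)$ are non-zero.

Apply \eqref{R1} and \eqref{R2} to $v^*$, and then apply $\ell$. With $\beta=\ell(G(w)v^*)/\ell(v^*)$, we get
\begin{align*}
\kappa\omega^*&=\lambda w\omega-(\theta-q^{-1}\theta')\beta+q^{-1}(\theta-\theta')d+c(w),\\
\kappa\omega&=\lambda w\omega^*-(\theta-q^{-1}\theta')\beta+q^{-1}(\theta-\theta')d^*+c(w).
\end{align*}
Subtracting,
$$(\kappa+\lambda w)(\omega-\omega^*)=-q^{-1}(\theta-\theta')(d-d^*).$$
Using $v$ and $\ell^*$ in place of $v^*$ and $\ell$, we get
$$(\kappa+\lambda w)(\omega-\omega^*)=(\theta-\theta')(d-d^*).$$
So $d=d^*$ and $\omega=\omega^*$. As $\tau$ fixes $Z$, Proposition 3.8(b) gives $V\simeq V^\tau$, a contradiction.
\end{proof}

We now return to $\Cusp$. A \emph{type} is a tuple $r=(r_q)_{q\mid\stufe_*}$ with $0\le r_q\le n$. We write $m<r$ if $m\ne r$ and $m_q\le r_q$ for all $q$. Let $\Cusp_r$ consist of the forms of type $r_q$ at each $q$, and let $E_r$ be the orthogonal projection onto $\Cusp_r$. Thus $\Cusp=\bigoplus_r\Cusp_r$. We set
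$$\Cusp_r^{\rm new}=\{F\in\Cusp_r:\ F\perp\T\,\Cusp_m\text{ for all }m<r\}.$$
A \emph{newform} of type $r$ is a non-zero $F\in\Cusp_r^{\rm new}$ that is an eigenform for $E_rh$ for every $h\in\h$.

\begin{thm}
Let $n,k\in\Z_+$, let $\stufe$ be square-free, and let $\chi$ be any character modulo $\stufe$.

{\rm(a)} Each constituent $\V$ of $\Cusp$ contains a newform $F$, unique up to a scalar, and $\V=\T F$. Conversely, each newform generates a constituent.

{\rm(b)} There are newforms $F_1,\ldots,F_l$ so that
$$\Cusp=\T F_1\oplus\cdots\oplus\T F_l,$$
the sum being orthogonal. The $F_i$ of type $r$ form an orthogonal basis for $\Cusp_r^{\rm new}$.

{\rm(c)} Two newforms generate isomorphic constituents if and only if they have the same type $r$ and the same eigenvalues for $\h_p$ at each $p\nmid\stufe_*$, and for $Z$, the $W_j$ and the $E_rG_j$ at each $q\mid\stufe_*$.

{\rm(d)} When $\chi=1$, statements {\rm(a)} and {\rm(b)} remain true if $\h$ and $\T$ are replaced by $\widetilde\h$ and $\widetilde\T$ throughout, including in the definitions.
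\end{thm}

\begin{proof}
Write $\Cusp$ as an orthogonal sum of constituents $\V_1,\ldots,\V_l$; any given constituent can be taken as $\V_1$. Each $\V_i$ is a tensor product of irreducible $\h_p$-modules, and by Lemma 3.1 the factors with $p\nmid\stufe_*$ have dimension 1. By Proposition 3.8(a) and \eqref{classical}, there is a least type $r(i)$ occurring in $\V_i$, the space $\V_i\cap\Cusp_{r(i)}$ is a line $\C F_i$, and $\V_i=\T F_i$. It follows that
$$\sum_{m<r}\T\,\Cusp_m=\bigoplus_{r(i)<r}\V_i,\qquad\text{and so}\qquad\Cusp_r^{\rm new}=\bigoplus_{r(i)=r}\C F_i.$$
Each $E_{r(i)}h$ preserves the line $\C F_i$, so $F_i$ is a newform. This proves (b) and the first part of (a).

Proposition 3.8(b) proves (c) for the $F_i$. An arbitrary newform is a linear combination of forms $F_i$ of one type and with the same eigenvalues. The corresponding $\V_i$ are isomorphic, by isomorphisms matching the $F_i$, so the newform generates an irreducible module. This completes the proofs of (a) and (c).

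For (d) we argue in the same way, using Proposition 3.9. In the last step we use the fact that the eigenvalues $\langle hF_i,F_i\rangle/\langle F_i,F_i\rangle$, $h\in\widetilde\h$, determine the annihilator of $F_i$, and hence determine $\V_i$ up to isomorphism.
\end{proof}

\begin{thm}
The space $\Cusp$ has an orthogonal basis of simultaneous eigenforms for the algebras $\h_p$ with $p\nmid\stufe_*$, and for $Z$ and $W_0,\ldots,W_{n-1}$ at every $q\mid\stufe_*$. In each constituent, the common eigenspaces of the $W_j$ have dimension 1. In each constituent, the non-zero common eigenspaces of the classical algebra $\T$ also have dimension 1.
\end{thm}

\begin{proof}
Let $\V$ be a constituent. The algebras $Z$, and the $\h_p$ with $p\nmid\stufe_*$, act on $\V$ by scalars. The $W_j$ are commuting self-adjoint operators, so we obtain the basis.

Suppose $\V=\mathcal Cx$ for some commutative algebra $\mathcal C$ and some $x\in\V$. A common eigenvector for $\mathcal C^\dagger$ that is orthogonal to $x$ is orthogonal to $\V$. So the common eigenspaces of $\mathcal C^\dagger$ have dimension at most 1. By Proposition 3.8(c), we can take for $\mathcal C$ the algebra generated by the $W_j$ at all $q\mid\stufe_*$. By Proposition 3.8(a) and \eqref{classical}, we can also take $\mathcal C=\T^\dagger$.
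\end{proof}

The following corollary is the only place where we rely on Arthur's classification.

\begin{cor}
Two newforms with the same type and the same eigenvalues in Theorem 3.10{\rm(c)} are proportional. Hence the decomposition in Theorem 3.10{\rm(b)} is unique.
\end{cor}

\begin{proof}
By \cite[Theorem 1.5.2]{Ar}, the discrete spectrum of $Sp_n$ is a sum of disjoint subsets of global Arthur packets. So the multiplicity of a representation is at most the product of the multiplicities of its components in the local packets. The $p$-adic packets are multiplicity free \cite{Mo}. The lowest weight module of scalar weight $k$ occurs at most once in each real packet, by \cite{MR} for $k\le n$ and by \cite{AMR} for $k>n$. Hence distinct constituents of $\Cusp$ are not isomorphic, and we apply Theorem 3.10.
\end{proof}

Lastly we relate the type of a newform to its conductor. Take $\chi=1$ and a newform as in Theorem 3.10(d), and let $\Pi$ be the representation of $PGSp_n(\A)$ that it generates. For $q\mid\stufe$, the component $\Pi_q$ has a Kazhdan--Lusztig parameter $(s,N,\eta)$ \cite{KL}. Here $N\in\mathfrak{so}_{2n+1}(\C)$ is nilpotent, and $\eta$ is a representation of the component group of the centraliser of $(s,N)$. We normalise so that $N$ is regular for the Steinberg representation. The exponent of $q$ in the conductor of the standard $L$-function is $f_q=\rank N$.

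\begin{thm}
If the newform has type $r$, then $f_q\le2r_q$ for all $q\mid\stufe$. If $\Pi_q$ is generic, then $f_q=2r_q$.
\end{thm}

\begin{proof}
We identify modules for $H_0$ with representations of the Weyl group, and we let $\mathcal X_N$ be the Springer fibre of $N$. We use three known facts.

(i) The Iwahori-fixed vectors in $\Pi_q$ form a quotient of a standard module, whose restriction to $H_0$ is the $\eta$-multiplicity space in $\sgn\otimes H^*(\mathcal X_N)$ \cite{KL}, \cite[\S5]{Re2}. If $\Pi_q$ is generic, then $\eta=1$ and the standard module is irreducible \cite{BMoy}, \cite{Re1}.

(ii) The Springer representation of an orbit $\Orb$ with trivial local system occurs in $H^*(\mathcal X_N)$ exactly when $N\in\overline\Orb$, and then it occurs in the invariants of the component group. If the sign character of $\Sn$ occurs in $H^*(\mathcal X_N)$, then $N$ lies in the closure of the Richardson orbit for the Levi subgroup $GL_n$ \cite{BMac}.

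(iii) Put $\Orb_0=\{0\}$. For $1\le m\le m_0=\lfloor(n+1)/2\rfloor$, let $\Orb_m$ have Jordan type $(3,2^{2m-2},1^{2n-4m+2})$. The Springer representation of $\Orb_m$ with trivial local system is $((1^m),(1^{n-m}))$, by the algorithm in \cite[\S13.3]{Ca}.

The representation in (iii) is $\sgn\otimes\rho_m$, and the Richardson orbit in (ii) is $\Orb_{m_0}$. Since $\Pi_q$ has a $J_q$-fixed vector, $N\in\overline\Orb_{m_0}$. For such $N$ and $m\le m_0$, the dominance order shows that $N\in\overline\Orb_m$ exactly when $\rank N\le2m$. So no type less than $f_q/2$ occurs in the standard module, and type $f_q/2$ does occur when $\eta=1$. The theorem now follows from (i).
\end{proof}

\smallskip\noindent{\bf Remarks.}
(1) When $n=1$ and $\chi=1$, type 0 at $q$ means level $\stufe/q$, and type 1 means trace zero to level $\stufe/q$. The space $\Cusp_r^{\rm new}$ of Theorem 3.10(d) is then the Atkin--Lehner new space of level $\prod q^{r_q}$.

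(2) The action of $T(q)$ and $T_j(q^2)$ on Fourier coefficients is given by explicit finite sums \cite{HW}. So Theorem 3.10 expresses the Fourier coefficients of all cusp forms of square-free level in terms of those of the newforms. This is the analogue for cusp forms of \cite[Theorem 3.12]{W1}.

(3) Propositions 3.8 and 3.9 do not require the module to be unitary. They therefore apply to irreducible Hecke modules of Siegel or Klingen Eisenstein series as well.

(4) We use that $\stufe$ is square-free to place an Iwahori subgroup inside $J_q$. We prove nothing here for levels divisible by the square of a prime.

\end{document}
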